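# The Index and Degree of a Unipolar ℚ-Fano Variety and the Dimension of Its Singular Locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a log-terminal Fano $n$-fold whose divisor class group has rank 1. Assume that $rK_X$ is Cartier and that the singular locus, or just the non-factorial locus, has dimension $<p$. Put $m=n-p$, and let $v$ be the $p$-th term of the sequence $v_0=1,\ v_{j+1}=v_j(rv_j+1)$. We show that (i) the Weil index of $X$ is at most $v(v+m)$, which is sharp when $m$ is prime to $v$; (ii) for $m\ge4$, the largest possible value of $(r^p(-K_X)^n)^{1/m}$ is $mv(v+m/\log m)$, up to absolute constant factors. Thus the doubly exponential growth of these invariants is governed by the dimension of the singular locus rather than that of $X$. The proof estimates all the slopes of one sheaf of first-order differential operators.

**Contents**

Introduction

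1. Preliminaries
   - 1.1 The cone
   - 1.2 Differential operators
   - 1.3 Slopes on a curve
   - 1.4 Slopes on $X$
2. Slopes and leaves
   - 2.1 An upper bound for the degree of a leaf
   - 2.2 A lower bound
3. Positivity of the operator sheaf
4. Conclusion

## Introduction

This paper determines how large the index and the degree of a singular Fano variety of Picard number 1 can be. We work over $\mathbb C$ and first fix some terms.

A *ℚ-Fano variety* is a normal projective variety $X$ with $-K_X$ ℚ-Cartier and ample. Following Ran [R], we call it *unipolar* if $\mathrm{Cl}(X)$ has rank 1; it is then ℚ-factorial. Its *index* $i(X)$ is the largest integer $i$ such that $-K_X\equiv iD$ for a Weil divisor $D$.

We say that $X$ is *factorial in dimension $p$* if every Weil divisor is Cartier outside a closed set of dimension $<p$. For $p=0$ this means locally factorial. The condition holds whenever $\dim\mathrm{Sing}\,X<p$, so it always holds for $p=\dim X-1$.

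Throughout, $n\ge2$, $r\ge1$ and $0\le p\le n-1$ are integers, and
$$m=n-p,\qquad v_0=1,\qquad v_{j+1}=v_j(rv_j+1),\qquad v=v_p .$$
For $r=1$ the $v_j$ are $1,2,6,42,1806,\dots$. In general $v<(r+1)^{2^p}$, independently of $n$.

**Theorem 1.** *Let $X$ be a log-terminal unipolar ℚ-Fano $n$-fold with $rK_X$ Cartier. Suppose $-K_X\equiv hD$, where $h\in\mathbb Q$ and $D$ is a Weil divisor that is Cartier outside a closed set of dimension $<p$. Then*
$$h\le v(v+m).\tag{0.1}$$
*In particular $i(X)\le v(v+m)$ if $X$ is factorial in dimension $p$. If $\gcd(m,v)=1$, equality holds for a weighted projective space whose singular locus has dimension $<p$.*

**Theorem 2.** *Let $V$ be the supremum of $(-K_X)^n$ over the log-terminal unipolar ℚ-Fano $n$-folds that have $rK_X$ Cartier and are factorial in dimension $p$.*

*(i) If $m\ge2$, then*
$$V\le r^{-p}\Big(8\,mv\Big(v+\frac m{\log m}\Big)\Big)^m.\tag{0.2}$$
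*If $m=1$, then $V\le 4r^{-p}v^3$.*

*(ii) There is an absolute constant $c>0$ such that, for all $r,p$ and all $m\ge4$,*
$$V\ge r^{-p}\Big(c\,mv\Big(v+\frac m{\log m}\Big)\Big)^m.\tag{0.3}$$

**Corollary 3.** *Let $X$ be a log-terminal unipolar ℚ-Fano $n$-fold with isolated singularities and $rK_X$ Cartier. Then $i(X)\le(r+1)(n+r)$. If $X$ is Gorenstein, then*
$$i(X)\le 2n+2,\qquad (-K_X)^n\le (Cn^2/\log n)^n$$
*for an absolute constant $C$. For even $n$, the index $2n+2$ is attained by $\mathbb P(1^{n-1},2,n+1)$.*

*Proof.* Take $p=1$, so that $v=r+1$. The last assertion is a case of Example 4.2. ∎

For $p=0$, (0.1) is the Kobayashi–Ochiai inequality $h\le n+1$ [KO]. For smooth unipolar $X$, work of Campana, Nadel and Kollár–Miyaoka–Mori gives $(-K_X)^n\le (n(n+1))^n$; see [K1]. Ran [R] used differential operators to treat singular $X$. His estimates $i\le t(n+1)$ and $(-K_X)^n\le t^n(n+1)^{2n}$ involve an integer $t$ that makes *every* Weil divisor Cartier, and he replaces $t$ by the Cartier index of $K_X$ only for terminal threefolds.

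McKernan [Mc] bounded the degree in terms of $n$ and $r$, explicitly in the unipolar case. Boundedness in general is due to Hacon–McKernan–Xu [HMX] and Birkar [Bi]. Bie–Du–Yu [BDY] found the optimal power of $\epsilon$ in the degree bound for $\epsilon$-lc Fano varieties of fixed dimension.

Any bound in terms of $n$ and $r$ alone must be doubly exponential in $n$, as the toric examples of Nill, Bäuerle and Wang show [N], [Ba], [W]. The Kobayashi–Ochiai inequality and Wang's conjectured bound for the Gorenstein index [W, §3] are, in the unipolar case, the two ends $p=0$ and $p=n-1$ of (0.1). Our main concern is the range between them.

The closest earlier result is that of Bie and Yu [BY], who obtain sharp degree bounds for Gorenstein unipolar fourfolds, including the case of a finite non-Cartier locus. I know of no earlier bound, linear in $n$, for the index of Gorenstein Fano varieties with isolated singularities.

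We do not settle the conjecture, recalled in [R], that a *smooth* unipolar Fano has degree at most $(n+1)^n$. The examples proving (0.3) are allowed to have large factorial singular loci. Nor do we classify the cases of equality in (0.1).

As in [R], the proof uses slopes of differential operators and no rational curves. The sheaf of first-order operators on $\mathcal O(D)$ has $n+1$ Harder–Narasimhan slopes, whose sum is $h$. For a weighted projective space they are the weights, and we show that in general they obey the same kind of inequalities as weights do. Each term of the filtration defines a foliation on the cone over $X$, and the degree of its leaves is at most the reciprocal of the product of its slopes. Two integrality statements bound that degree from below. One comes from discrepancies. The other holds because $p$ general Cartier divisors have no common point on the non-factorial locus.

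Sect. 1 collects preliminaries. Sect. 2 estimates the degrees of leaves. Sect. 3 treats discrepancies, and is where log-terminality is needed. Sect. 4 contains the numerical conclusion and the examples.

**Acknowledgement of sources.** Counting sections along a formal graph is the algebraicity method of Bost [Bo] and Bogomolov–McQuillan [BM]. Volume bounds from slopes and jets appear in [R] and [LZ]. Bie and Yu [BY] use all the slopes, together with integrality and discrepancies on a general leaf, in dimension 4. For $r=1$, inequality (3.2) has the form of Averkov's inequalities for lattice simplices [A]. The proof of Lemma 4.1 follows Soundararajan [S]. The choice of an index near $m/\log m$ in the last example follows Debarre [D].

## 1. Preliminaries

### 1.1 The cone

Fix $X,D,h$ as in Theorem 1. We may assume $h\ge1$. Put
$$R=\bigoplus_{j\ge0}H^0(X,jD),\qquad \hat X=\operatorname{Spec}R,\qquad Y=\operatorname{Proj}R[z],\quad \deg z=1 .$$
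Then $Y$ is normal, and is the union of $\hat X$ and the ample divisor $H=\{z=0\}\cong X$. We have $H^{n+1}=D^n$.

Let $o$ be the vertex and $\rho:Y\setminus o\to X$ the projection. Let $X^0$ be the smooth locus of $X$. Then $Y^0=\rho^{-1}(X^0)$ is the total space of $\mathcal O(D)$, with zero section $H$, and its complement has codimension $\ge2$. Hence $\mathrm{Cl}(Y)\cong\mathrm{Cl}(X)$ and $Y$ is ℚ-factorial. Put
$$L=-r(K_Y+H)\equiv rhH .$$

**Lemma 1.1.** *The divisor $H$ is Cartier outside a closed set of dimension $<p$, and $L$ is Cartier outside $o$. Every exceptional divisor $E$ over $Y$ whose centre is not $o$ has log discrepancy $a(E;Y,H)\ge1/r$.*

*Proof.* The divisor $H$ is Cartier away from its support, and also at the points of $H\cong X$ where $D$ is Cartier. Outside $o$ we have $K_Y+H\sim\rho^*K_X$, because this holds on $Y^0$. This gives the assertion on $L$.

Locally on $X$, let $\tilde X$ be the index-one cover for $D$. It is étale in codimension 1, hence log-terminal. Over this open set, $(Y\setminus o,H)$ is the quotient of the plt pair $(\tilde X\times\mathbb A^1,\tilde X\times0)$ by a cyclic group acting freely in codimension 1. So it is plt [KM, 5.20]. Thus $a(E;Y,H)$ is a positive element of $\frac1r\mathbb Z$. ∎

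### 1.2 Differential operators

Let $\mathcal E$ be the reflexive extension to $X$ of the sheaf of differential operators of order $\le1$ on $\mathcal O_{X^0}(D)$. On $X^0$ there is the Atiyah sequence
$$0\to\mathcal O\to\mathcal E\to T_X\to0 .$$
So $\mathcal E$ has rank $n+1$ and $c_1(\mathcal E)\equiv hD$. Its sections are the $\mathbb G_m$-invariant vector fields on the torsor $Y^0\setminus H\to X^0$, and
$$\rho^*\mathcal E=T_Y(-\log H)\quad\text{on }Y^0.\tag{1.1}$$

### 1.3 Slopes on a curve

The slopes of a sheaf are those of its Harder–Narasimhan (HN) quotients, each repeated according to its rank.

**Lemma 1.2.** *Let $M$ be a line bundle of degree $\ell>0$ on a smooth projective curve. Let $F$ be a bundle with slopes $\ell x_1,\dots,\ell x_k$, all positive. Then*
$$\sum_{j\ge0}h^0(S^jF^*\otimes M^e)\le\frac{\ell\,e^{k+1}}{(k+1)!\,x_1\cdots x_k}+O(e^k).$$

*Proof.* In characteristic 0, tensor products and symmetric powers of semistable bundles are semistable. So the slopes of $S^jF^*\otimes M^e$ are the numbers $\ell(e-x\cdot\alpha)$, for $\alpha\in\mathbb N^k$ with $|\alpha|=j$.

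A semistable bundle of slope $\mu$ has no sections if $\mu<0$, and has $h^0\le(\mu+1)\cdot\mathrm{rank}$ otherwise. The sum is therefore at most
$$\sum_{x\cdot\alpha\le e}\big(\ell(e-x\cdot\alpha)+1\big).$$
Comparison with the integral over the simplex gives the result. ∎

### 1.4 Slopes on $X$

We compute slopes on $X$ against $D^{n-1}/D^n$, so that $\mathcal O(D)$ has slope 1. Let
$$x_1\ge\dots\ge x_{n+1},\qquad \sum x_j=h,$$
be the slopes of $\mathcal E$. Call $k$ a *break* if it is the rank of a nonzero term $\mathcal F_k$ of the HN filtration. In particular $n+1$ is a break.

By $C$ we denote a general complete intersection curve of sufficiently high degree. It lies in $X^0$, the $\mathcal F_k$ are subbundles near it, and they restrict to the HN filtration of $\mathcal E|_C$ [F].

Suppose $k$ is a break with $x_k>0$. The bracket induces an $\mathcal O_X$-linear map $\bigwedge^2\mathcal F_k\to\mathcal E/\mathcal F_k$. It vanishes, since the slopes of the source are at least $2x_k$ and those of the target are less than $x_k$. Hence $\mathcal F_k$ defines a $\mathbb G_m$-invariant foliation of rank $k$ on $Y$.

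## 2. Slopes and leaves

In this section $k$ is a break with $x_k>0$, and $\mathcal F=\mathcal F_k$.

### 2.1 An upper bound for the degree of a leaf

**Proposition 2.1.** *The general leaf of $\mathcal F$ is algebraic. If $\Phi\subset Y$ is its closure, then*
$$d_k:=H^k\cdot\Phi\le\frac1{x_1\cdots x_k}.\tag{2.1}$$

*Proof.* Let $\ell=D\cdot C$. We twist $Y$ by the $\mathbb G_m$-torsor $P=(Y^0\setminus H)|_C$, obtaining
$$\phi:\ \mathcal Y=(Y\times P)/\mathbb G_m=\operatorname{Proj}_C\Big(\bigoplus_jR_j\otimes\mathcal O_C(-jD)\Big)[z]\longrightarrow C .$$
This is a locally trivial bundle with fibre $Y$. The diagonal map $P\to Y\times P$ gives a section $\sigma$. It is disjoint from $\mathcal H=\{z=0\}$ and has normal bundle $\mathcal E|_C$.

Put $A=\mathcal H+\phi^*(D|_C)$. For large divisible $e$, the spaces $R_e$ and $z^e\otimes H^0(C,eD)$ consist of sections of $eA$, and together they have no common zero. So $A$ is nef. Also $A|_\sigma=D|_C$.

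The foliation is $\mathbb G_m$-invariant, so it induces a foliation on $\mathcal Y$. This is tangent to the fibres of $\phi$ and regular along $\sigma$. The local leaves through the points of $\sigma$ form a smooth analytic germ $U$ of dimension $k+1$, in which $\sigma$ has normal bundle $\mathcal F|_C$.

Let $G$ be the Zariski closure of $U$, let $g=\dim G$, and let $G_c$ be a general fibre of $G\to C$. Since $A$ is nef and $G\not\subset\mathcal H$,
$$A^g\cdot G=A^{g-1}\cdot\mathcal H\cdot G+\ell\,H^{g-1}\cdot G_c\ \ge\ \ell\,H^{g-1}\cdot G_c>0.\tag{2.2}$$
A section on $G$ is determined by its restriction to $U$. Filtering by order of vanishing along $\sigma$ gives
$$h^0(G,eA)\le\sum_jh^0\big(C,S^j\mathcal F^*\otimes\mathcal O_C(eD)\big).$$
By (2.2), asymptotic Riemann–Roch and Lemma 1.2, it follows that $g=k+1$ and
$$A^{k+1}\cdot G\le \frac{\ell}{x_1\cdots x_k}.$$

Thus the leaf through $\sigma(c)$ is dense in a component of $G_c$. As $C$ passes through a general point of $X$, the general leaf is algebraic and $d_k\le H^k\cdot G_c$. Now (2.2) gives (2.1). ∎

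For $k=n+1$ we have $\Phi=Y$ and $d_{n+1}=D^n$.

For $k\le n$, let $K\subset\mathbb C(Y)$ be the field of rational first integrals. It is algebraically closed in $\mathbb C(Y)$, and by Proposition 2.1 it has transcendence degree $n+1-k$. Call a prime divisor over $Y$ *vertical* if its valuation is nontrivial on $K$, and *horizontal* otherwise.

A vertical divisor on $Y$ is invariant under the foliation. Indeed, at its generic point some first integral has the form $ub^\nu$, where $b$ is a local equation, $u$ is a unit and $\nu\ne0$. Hence $\xi(b)/b$ is regular for every regular vector field $\xi$ tangent to the foliation.

### 2.2 A lower bound

**Lemma 2.2.** *If $k\le n$, then $H$ is vertical and $o\notin\Phi$.*

*Proof.* The foliation is $\mathbb G_m$-invariant, so the lowest-degree part of a first integral is again a first integral. Apply this to a nonconstant element of $K$, after subtracting a constant if necessary. We get a nonconstant homogeneous element of $K$.

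Its divisor on $\hat X$ is nonzero, since the units of $R$ are constant. So there is a prime divisor $B\subset X$ whose cone is invariant. As $X$ is unipolar, some multiple of $B$ is the divisor of an element $s\in R_e$ with $e>0$.

Invariance means that $\xi\mapsto\xi(s)/s$ is a homomorphism $\mathcal F\to\mathcal O_X$. It vanishes because $x_k>0$. Hence $s/z^e\in K$. This function has a pole along $H$, vanishes at $o$, and is a nonzero constant on the general leaf. ∎

**Proposition 2.3.** *If $k\ge p$, then $(rh)^pd_k\ge1$. Consequently*
$$x_1\cdots x_k\le(rh)^p.\tag{2.3}$$

*Proof.* Suppose first that $k\le n$. By Lemmas 1.1 and 2.2, $L$ is Cartier along $\Phi$. Write $L|_\Phi=A_1-A_2$ with $A_1,A_2$ very ample.

The non-Cartier locus of $H$ has dimension $<p$. So each product $A_1^jA_2^{p-j}$ is represented by an integral cycle on $\Phi$ that misses this locus. Therefore
$$(rh)^pd_k=L^p\cdot H^{k-p}\cdot\Phi$$
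is an integer, and it is positive.

For $k=n+1$, the same argument on $X$ applies to $(rh)^pD^n=(-rK_X)^p\cdot D^{n-p}$. Finally, (2.3) follows from (2.1). ∎

## 3. Positivity of the operator sheaf

We now show that the quotient of $\mathcal E$ by a term of the filtration cannot have too small a degree.

**Proposition 3.1.** *Let $k\le n$ be a break with $x_k>0$, and let $\tau=x_{k+1}+\dots+x_{n+1}$. Then*
$$\tau\,r^kh^{k-1}d_k\ge1.\tag{3.1}$$

*Proof.* Let $Z$ be a normal projective model of $K$. Let $Y'$ be the normalized graph of $Y\dashrightarrow Z$, with projections $\pi:Y'\to Y$ and $f:Y'\to Z$. A general fibre $\Phi'$ of $f$ maps finitely and birationally onto $\Phi$.

Let $\omega$ be the pullback of a nonzero rational form of top degree on $Z$. By generic smoothness, $\omega$ is regular at the generic point of every horizontal divisor, and its restriction to that divisor is nonzero. Put
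$$N=-\operatorname{div}_Y(\omega)-H .$$
All components of $N$ are vertical.

The divisor $-\operatorname{div}_Y(\omega)$ represents $c_1$ of the normal sheaf of the foliation. Since $H$ is invariant, the tangent sheaf of the foliation lies in $T_Y(-\log H)$, and on $Y^0$ it equals $\rho^*\mathcal F_k$. So (1.1) gives
$$N\equiv\tau H .$$

*Claim. If $E\subset Y'$ is a horizontal $\pi$-exceptional prime divisor, then $\operatorname{ord}_E\pi^*N\ge1/r$.*

Let $W=\pi(E)$. It meets $\Phi$, so $W\ne o$.

The fibres of $E\to W$ have positive dimension and map finitely to $Z$. They therefore meet the preimage of a general very ample divisor of $Z$. No component of this preimage is exceptional, so $W$ lies in a vertical prime divisor $B\subset Y$. Let $b\in\mathcal O_{Y,W}$ be an equation for a Cartier multiple of $B$.

The map $E\to W\times Z$ is finite, and $\mathbb C(E)$ has transcendence degree $k-1$ over $K$. So we can choose $y_1,\dots,y_{k-1}\in\mathcal O_{Y,W}$ whose restrictions to $E$ are algebraically independent over $K$. Consider the top form
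$$\eta=\omega\wedge dy_1\wedge\dots\wedge dy_{k-1}\wedge\frac{db}b .$$
It has a simple pole along $E$, because its residue is a nonzero multiple of $(\omega\wedge dy_1\wedge\dots\wedge dy_{k-1})|_E$.

On the other hand $B$ is invariant, so wedging $\omega$ with $db/b$ does not lower its order along $B$. Hence $\operatorname{div}_Y\eta\ge\operatorname{div}_Y\omega$ near the generic point of $W$. Computing the log discrepancy with $\eta$, we get
$$a(E;Y,H)=1+\operatorname{ord}_E\eta-\operatorname{ord}_E\pi^*(\operatorname{div}_Y\eta+H)\le\operatorname{ord}_E\pi^*N .$$
The Claim now follows from Lemma 1.1.

The divisors $N$ and $H$ are vertical. So the restrictions of $\pi^*N$ and $\pi^*H$ to $\Phi'$ are supported on horizontal exceptional divisors. There is at least one such divisor, because $\pi^*H|_{\Phi'}$ is ample. Since $\pi^*L|_{\Phi'}$ is ample and Cartier, the Claim gives
$$\tau(rh)^{k-1}d_k=\pi^*N\cdot(\pi^*L)^{k-1}\cdot\Phi'\ge\frac1r .\qquad∎$$

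We collect the results in normalized form. Put
$$\beta_j=x_j/h,\qquad P_k=\beta_1\cdots\beta_k,\qquad t_k=\sum_{j>k}\beta_j ,$$
so that $P_0=t_0=1$.

**Corollary 3.2.** *All $\beta_j$ are positive, and*
$$P_k\le r^kt_k\qquad(0\le k\le n),\tag{3.2}$$
$$P_k\le r^ph^{p-k}\qquad(0\le k\le n+1),\tag{3.3}$$
$$(-K_X)^n\le \frac1{hP_{n+1}}.\tag{3.4}$$

*Proof.* The number $k$ of positive slopes is a break. If $k\le n$, then $\tau\le0$, contrary to (3.1). So all slopes are positive.

At a break, (3.2) follows from (3.1) and (2.1). At any other $k\ge1$ we have $t_k\ge\beta_{k+1}=\beta_k\ge P_k$.

For $k\le p$, (3.3) is trivial because $h\ge1$. At a break $k\ge p$ it is (2.3). The logarithms of both sides are affine in $k$ from $0$ to the first break, and between consecutive breaks. So (3.3) holds for all $k$.

Finally, (3.4) is (2.1) for $k=n+1$. ∎

## 4. Conclusion

For $1\le j\le p$ put
$$\gamma_j=\frac1{v_{j-1}}-\frac1{v_j}=\frac r{rv_{j-1}+1}=\frac{rv_{j-1}}{v_j}.$$
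Then for $k\le p$,
$$\gamma_1\cdots\gamma_k=\frac{r^k}{v_k},\qquad \gamma_1+\dots+\gamma_k=1-\frac1{v_k}.$$

**Lemma 4.1.** *We have*
$$t_e\ge 1/v_e\qquad(0\le e\le p),\tag{4.1}$$
$$h\le v\,(v+e-p-1+ht_e)\qquad(p<e\le n+1).\tag{4.2}$$

*Proof.* Extend the sequence by setting $\gamma_{p+1}=v/h$, and $\gamma_j=1/h$ for $j>p+1$. Then (3.3) says that $P_k\le\gamma_1\cdots\gamma_k$ for $k>p$. Both assertions amount to
$$\beta_1+\dots+\beta_e\le\gamma_1+\dots+\gamma_e .$$

Let $l$ be the largest index with $0\le l\le\min(e,p)$ and $P_l\ge\gamma_1\cdots\gamma_l$. By (3.2), $t_l\ge1/v_l$. That is, $\sum_{j\le l}\beta_j\le\sum_{j\le l}\gamma_j$.

By the choice of $l$, we have $\sum_{l<j\le k}\log(\beta_j/\gamma_j)\le0$ for every $k$ with $l<k\le e$. The $\beta_j$ are positive and nonincreasing, so summation by parts gives
$$\sum_{l<j\le e}(\beta_j-\gamma_j)\le\sum_{l<j\le e}\beta_j\log\frac{\beta_j}{\gamma_j}\le0 .$$
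Adding the two estimates proves the lemma. ∎

*Proof of (0.1).* Take $e=n+1$ in (4.2). ∎

*Proof of Theorem 2(i).* By (0.1), the Weil divisors modulo numerical equivalence form a discrete subgroup of $\mathbb Q$. Take $D$ to be its ample generator, so that $h=i(X)$. The slopes of each HN quotient then add up to a positive integer.

Let $a$ be the number of indices $j\ge p+2$ with $x_j\ge m^{-1/2}$, so $0\le a\le m$. Taking $e=p+1+a$ in (4.2) gives
$$h\le h_1:=v(v+a+\sqrt m).$$

Put $h_2=\max(h,v\sqrt m)$. We claim that $\beta_{n+1}\ge1/(2mh_2)$. If the last HN quotient has rank at most $m+1$, then $x_{n+1}\ge1/(m+1)$, which suffices. Otherwise $\beta_{p+1}=\dots=\beta_{n+1}$, and (4.1) gives $\beta_{n+1}\ge1/((m+1)v)$.

Define a comparison sequence by
$$\epsilon_j=\begin{cases}\gamma_j,& j\le p,\\ 1/(2\sqrt m\,h_2),& p+2\le j\le p+1+a,\\ 1/(2mh_2),& p+1+a<j\le n+1,\end{cases}$$
and choose $\epsilon_{p+1}$ so that $\sum\epsilon_j=1$. The last $m$ terms add up to at most $1/(2v)$, so $\epsilon_{p+1}\ge1/(2v)$.

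For every $k$ we have $\sum_{j>k}\epsilon_j\le t_k$. For $k\le p$ this is (4.1), and for $k>p$ it holds term by term. Since $1/\beta_j$ is nondecreasing, summation by parts gives
$$\sum\log\frac{\epsilon_j}{\beta_j}\le\sum\frac{\epsilon_j-\beta_j}{\beta_j}\le0 .$$
Thus $P_{n+1}\ge\prod\epsilon_j$, and (3.4) yields
$$r^p(-K_X)^n\le\frac{2v^2h_2^m}{h}\,(2m)^m\,m^{-a/2}.\tag{4.3}$$

For $m=1$ the right side is at most $4v^3$, as required.

Now let $m\ge2$. If $h_2=h$, then $v^2h_2^m/h\le h_1^m$, because $v^2\le h_1$ and $h\le h_1$. If $h_2=v\sqrt m$, then $v^2h_2^m\le2h_1^m$, because
$$(v+\sqrt m)^m\ge\tbinom m2v^2m^{m/2-1}\ge\tfrac12v^2m^{m/2}.$$
In both cases (4.3) gives
$$\big(r^p(-K_X)^n\big)^{1/m}\le4mv\,\big(v+\sqrt m+a\,m^{-a/2m}\big).$$
Each of $\sqrt m$ and $a\,m^{-a/2m}$ is at most $m/\log m$. This proves (0.2). ∎

It remains to construct the examples.

**Example 4.2.** Let $M$ be a log-terminal Fano variety of dimension $m-1$ with $\mathrm{Cl}(M)=\mathbb Z\Theta$, where $\Theta$ is ample and Cartier. Suppose $-K_M=b\Theta$ and $\gcd(b,v)=1$. The ring $S=\bigoplus H^0(M,j\Theta)$ is factorial, and $\operatorname{Spec}S$ is log-terminal [K2, §3.1]. For $m=1$ we take $S=\mathbb C[z]$ and $b=1$.

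Put $h=v(v+b)$ and $w_j=h\gamma_j$ for $1\le j\le p$. The numbers $rv_{j-1}+1$ are pairwise coprime and prime to $r$, and their product is $v$. It follows that:

- the $w_j$ are integers;
- $v$ and all the $w_j$ divide $rh$;
- $\gcd(v,w_1,\dots,w_p)=\gcd(v,r(v+b))=1$.

Define
$$X=\operatorname{Proj}S[y_0,\dots,y_p],\qquad\deg y_0=v,\quad\deg y_j=w_j .$$
It has dimension $n$. Nontrivial stabilizers of $\mathbb G_m$ occur only over a proper closed subset of $\mathbb P(v,w_1,\dots,w_p)\subset X$. This subset has dimension $<p$, hence codimension $\ge2$ in $X$.

Therefore $X$ is log-terminal, $\mathrm{Cl}(X)$ is generated by $\mathcal O(1)$, and $X$ is factorial in dimension $p$. Moreover
$$-K_X=\mathcal O\Big(b+v+\sum w_j\Big)=\mathcal O(h),$$
so $rK_X$ is Cartier. We obtain
$$i(X)=v(v+b),\qquad(-K_X)^n=\frac{h^n\,\Theta^{m-1}}{v\,w_1\cdots w_p}=r^{-p}\big(v(v+b)\big)^m\,\Theta^{m-1}.\tag{4.4}$$

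For $M=\mathbb P^{m-1}$ we have $b=m$ and $X=\mathbb P(1^m,v,w_1,\dots,w_p)$. Its singular locus has dimension $<p$. This completes the proof of Theorem 1.

**Example 4.3.** Let $b\ge1$ and $f\ge2$. We construct a log-terminal Fano variety $M$ of dimension $b+f$ such that $\mathrm{Cl}(M)=\mathbb Z\Theta$ with $\Theta$ Cartier, $-K_M=b\Theta$, and
$$\Theta^{b+f}\ge(c_0f)^f\tag{4.5}$$
for an absolute constant $c_0>0$.

Write $f=3g-5+j$ with $g\ge2$ and $j\in\{1,2,3\}$. Let $M_g$ be the moduli space of stable rank-2 bundles with fixed determinant of odd degree on a hyperelliptic curve of genus $g$. It is a smooth Fano variety of dimension $3g-3$, with Picard group $\mathbb Z\Theta$ and $-K=2\Theta$ [Ra]. The class $\Theta$ is very ample [DR]. By Thaddeus's formula [T],
$$\Theta^{3g-3}=\frac{(3g-3)!}{(2g-2)!}\,2^{2g-2}(2^{2g-2}-2)\,|B_{2g-2}|\ \ge\ (3g-3)!\,(2/\pi)^{2g-2}.$$
Here we used the estimate $|B_{2k}|\ge2(2k)!/(2\pi)^{2k}$ for Bernoulli numbers.

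Take the projective cone over $(M_g,\Theta)$ a total of $b-2+2j$ times. The result is log-terminal, has class group $\mathbb Z\Theta$, and has $-K=(b+2j)\Theta$. Let $M$ be the intersection of $j$ general members of $|2\Theta|$. It is log-terminal, of dimension $b+f\ge3$, with $-K_M=b\Theta$.

By Ravindra–Srinivas [RS], a general member of an ample base-point-free system on a normal projective variety of dimension $\ge4$ has the same class group as the ambient variety. Hence $\mathrm{Cl}(M)=\mathbb Z\Theta$. The degree of $M$ is $2^j$ times that of $M_g$, and $|3g-3-f|\le1$. This gives (4.5).

*Proof of Theorem 2(ii).* Put
$$b=1+v\Big\lfloor\frac m{4v\log m}\Big\rfloor,\qquad f=m-1-b .$$
Then $\gcd(b,v)=1$ and $v+b\ge\max\big(v,\,m/(4\log m)\big)$.

Since $m\ge4$, we have $f\ge\max(2,m/3)$. Also $m-f\le2+m/(4\log m)$, so $m^{m-f}\le m^2\exp(m/4)$. By (4.5), the variety of Example 4.3 therefore satisfies $\Theta^{m-1}\ge(c_1m)^m$ for an absolute constant $c_1>0$. Substituting this in (4.4) gives (0.3). ∎
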